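\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On quantum dimensions and the module of minimal conformal weight
in vertex operator algebra theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\qdim}{qdim}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\begin{document}
\maketitle

\begin{abstract}
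We prove that for a simple $C_2$-cofinite vertex operator algebra of CFT
type with rigid module category, the quantum dimension of every module
exists and equals its Frobenius--Perron dimension. No positivity or
unitarity is assumed. We deduce that a strongly rational vertex operator
algebra has exactly one irreducible module of minimal conformal weight,
and that the lowest weight space of this module is one-dimensional. In
particular, we obtain M\"oller's positivity conjecture for orbifolds. The
proofs rest on an inequality for the graded dimensions of tensor product
modules.
\end{abstract}

\section{Introduction}

There are two natural ways to measure a module $W$ for a vertex operator
algebra $V$. The first uses the graded dimension
$\ch_W(q)=\sum_h(\dim W_{[h]})q^h$ and gives the \emph{quantum dimension}
\[
\qdim W=\lim_{q\to1^-}\frac{\ch_W(q)}{\ch_V(q)},
\]
if this limit exists. The second uses only the fusion rules and gives the
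Frobenius--Perron dimension $\FP W$. The purpose of this paper is to
prove that the two agree, and to settle by this means a basic question
about the spectrum of a nonunitary rational theory.

The expectation that they agree goes back to the work of Kac and Wakimoto
on affine Lie algebras \cite{KW}; see \cite{Lo} for the corresponding
problem for conformal nets and \cite{CG} for the logarithmic setting.
Suppose that $V$ is \emph{strongly rational}, that is, simple, rational,
$C_2$-cofinite, self-contragredient and of CFT type. Modular invariance
\cite{Z} expresses the behavior of graded dimensions near $q=1$ through a
sum of columns of the $S$-matrix, with one term for each irreducible
module of minimal conformal weight. Gannon \cite{G} observed that the
Perron--Frobenius column occurs in this sum. Dong, Jiao and Xu \cite{DJX}
developed the theory of quantum dimensions in the case where the sum has
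just one term, chiefly under the \emph{positivity condition} that every
irreducible module other than $V$ has positive conformal weight. To our
knowledge it has remained open whether other terms can occur. A related
question was raised by M\"oller \cite{Mo}, who conjectured that the
positivity condition passes from $V$ to its orbifolds, and who proved
that the twisted modules have nonnegative weights when $V$ is holomorphic.

We show that $\qdim=\FP$ whenever $V$ is simple, $C_2$-cofinite and of CFT
type and its module category is rigid (Theorem \ref{main}). The category
need not be semisimple, and modular invariance plays no role in the
argument. For strongly rational $V$ it follows that the minimal conformal
weight is attained by exactly one irreducible module, and in that module
by exactly one vector up to a scalar (Theorems \ref{unique} and
\ref{onedim}). M\"oller's conjecture is a consequence (Corollary
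\ref{moller}).

One step of our argument extends a fact used by Huang, Lepowsky, Li and
Zhang \cite{HLLZ} to compare the commutator formula with the Jacobi
identity. By reassociation, whatever can be obtained from a vector by
products of modes can be obtained by sums of single modes, and one then
asks whether the vacuum can be reached in this way (see Section 3 of
\cite{HLLZ}, which builds on \cite{DM} and \cite{Li}). In Section 2 we
carry this over to tensor products: any vector of $A\boxtimes B$ is the
leading part of a \emph{single} product $a\boxtimes b$. It matters that
one product is enough, since a sum of several would cost a multiplicative
constant in our estimates.

In Section 3 we apply intertwining operators to the first $D$ basis
vectors of a module and take exterior products. Four-point functions then
produce nonzero rational functions, and counting their zeros bounds sums
of weights up to an error linear in $D$. This count is in the spirit of
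the Wronskian method of \cite{MMS}. In Section 4 we convert these bounds
into an inequality for graded dimensions, in which the error becomes a
fixed power of $q$ and so disappears at $q=1$. Section 5 contains the
applications to strongly rational algebras. In an Appendix we use the same
method to compute the quantum dimensions in finite orbifolds of simple
vertex operator algebras, with no cofiniteness assumption.

We use the terminology of \cite{LL} and \cite{HLZ}. In the nonsemisimple
case rigidity remains a hypothesis of our main theorem; see \cite{Mc2}
for recent work on it. We make no claim about categories with infinitely
many irreducible objects.

\section{Leading terms in tensor product modules}

In Sections 2--4, $V\ne\C\one$ is a simple $C_2$-cofinite vertex operator
algebra of CFT type, so that $V_{(0)}=\C\one$ and there are no negative
weights. A \emph{module} is a grading-restricted generalized $V$-module
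$W=\coprod_hW_{[h]}$. We write $W'$ for its contragredient and
$\overline W$ for its algebraic completion. We shall use the following
known facts.

First, there are finitely many irreducible modules, and every module has
finite length and a projective cover \cite{H4}. All weights are rational,
and $\ch_W(q)$ converges for $0<q<1$ \cite{Mi}.

Second, the modules form a braided tensor category under the
$P(1)$-tensor product $\boxtimes$ \cite{H4}, \cite{HLZ}. We write $\Y$ for
the universal intertwining operator of type $\binom{A\boxtimes B}{A\;B}$
and set $a\boxtimes b=\Y(a,1)b\in\overline{A\boxtimes B}$. Then
\begin{equation}\label{conj}
\Y(a,z)b=z^{L(0)}\bigl(z^{-L(0)}a\boxtimes z^{-L(0)}b\bigr).
\end{equation}
By construction $(A\boxtimes B)'$ is a subspace of $(A\otimes B)^*$, so an
element of it that annihilates every $a\boxtimes b$ is zero.

Third, we have the associativity and commutativity of intertwining
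operators, together with their analytic continuation \cite{H1},
\cite{H4}, \cite{HLZ}. Given modules $A$, $B$, $N$ and $W$, let $\F$ be
the space of multivalued $\overline W$-valued functions $\Phi(a,b,e;z)$ on
$\C\setminus\{0,1\}$ obtained by continuing products of intertwining
operators, where $a\in A$, $b\in B$ and $e\in N$. The space $\F$ is
finite-dimensional and stable under monodromy. Each branch of each of its
elements has convergent expansions
\begin{align}
&\Y_\infty(a,z)(b\boxtimes e) &&\text{for }|z|>1,\label{einf}\\
&\Y_0(b,1)\Y(a,z)e &&\text{for }0<|z|<1,\label{ezero}\\
&\Y_1(\Y(a,z-1)b,1)e &&\text{for }0<|z-1|<1,\label{eone}
\end{align}
for suitable (logarithmic) intertwining operators $\Y_\infty$, $\Y_0$ and
$\Y_1$. Conversely, every iterate (\ref{eone}) continues to an element of
$\F$. Convergence is understood after pairing with $W'$.

For a series in real powers of a local coordinate $\zeta$ and in
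$\log\zeta$, the \emph{order} is the least exponent of $\zeta$ that
occurs. At $0$, $1$ and $\infty$ we take $\zeta=z$, $z-1$ and $1/z$. The
order of a vector-valued series is the least order of a coordinate.

\begin{lem}\label{cyclic}
Every nonzero module is infinite-dimensional and is generated by one
vector.
\end{lem}

\begin{proof}
On a finite-dimensional module, $L(n)=0$ for large $|n|$, and the Virasoro
relations then give $L(n)=0$ for all $n$. But $\omega\ne0$, and the simple
algebra $V$ acts faithfully on every nonzero module. This proves the first
assertion.

The quotient of a module $B$ by its radical is a finite direct sum of
irreducible modules. As these are infinite-dimensional, we can choose
$b\in B$ whose components in the summands of each isomorphism type are
linearly independent. By Schur's lemma, $b$ lies in no maximal submodule.
\end{proof}

We have:

\begin{prop}\label{single}
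Let $A$ and $B$ be modules and let $b$ generate $B$. For every
$u\in A\boxtimes B$ and every real $m$ there exists $a\in A$ such that
$a\boxtimes b$ and $u$ have the same components in all weights $\le m$.
\end{prop}

\begin{proof}
The part of $A\boxtimes B$ of weight $\le m$ is finite-dimensional. So it
suffices to show that if $t\in(A\boxtimes B)'$ annihilates $a\boxtimes b$
for all $a$, then $t=0$. Set
\[
B_t=\{b_1\in B\mid\langle t,a\boxtimes b_1\rangle=0
\text{ for all }a\in A\}.
\]
Let $b_1\in B_t$ and $v\in V$. By the Jacobi identity, the series
\[
\langle t,a\boxtimes Y(v,x)b_1\rangle\quad\text{and}\quad
\langle t,Y(v,x-1)a\boxtimes b_1\rangle
\]
are the expansions of one rational function at $x=0$ and at $x=1$. The
second series vanishes, and hence so does the first. Thus $B_t$ is a
submodule. It contains $b$, so $B_t=B$ and $t=0$.
\end{proof}

\begin{rema}
For $A=V$, Proposition \ref{single} refines the statement that the vectors
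$v_nb$ span the submodule generated by $b$, which is Proposition 3.4 of
\cite{HLLZ}. The full Jacobi identity is needed here. The conclusion fails
for the quasi-intertwining map in Example 2.8 of \cite{HLLZ}, the identity
map of $V\otimes V$ for a commutative algebra $V$ of dimension greater
than $1$, since the vectors $a\otimes\one$ do not span $V\otimes V$.
\end{rema}

\section{Exterior products of intertwining operators}

For an infinite-dimensional graded space $W$ of the kind considered here,
let $h_W(D)$ be the sum of its $D$ smallest weights, counted with
multiplicity. This is the lowest weight of $\bigwedge^DW$.

Fix a nonzero module $N$. Choose a homogeneous basis $e_1,e_2,\dots$ of
$N$, in order of increasing weight, such that $e_1,\dots,e_D$ span an
$L(0)$-stable subspace for every $D$. Let $e_1',e_2',\dots$ be the dual
basis of $N'$. \emph{From now on $C$ denotes a constant that is
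independent of $D$ and may change from one occurrence to the next.}

For a module $A$ and $a\in A$, set
\[
\Lambda_D(a)=(a\boxtimes e_1)\wedge\dots\wedge(a\boxtimes e_D).
\]
This lies in the algebraic completion of $\bigwedge^D(A\boxtimes N)$, and
each of its homogeneous components is a polynomial function of $a$.

\begin{defi}
A real sequence $\sigma=(\sigma_D)_{D\ge1}$ is a \emph{shift bound} for
$A$ if for each $a\in A$ there is a constant $C$ such that, for all $D$,
$\Lambda_D(a)$ has no nonzero component of weight less than
$h_N(D)+\sigma_D-CD$.
\end{defi}

\begin{rema}\label{easy}
If $A\boxtimes N\neq0$, then $\sigma_D=h_{A\boxtimes N}(D)-h_N(D)$ is a
shift bound for $A$. A shift bound for $A$ is also one for every quotient
of $A$, because the quotient map induces a weight-preserving map on
exterior powers.
\end{rema}

\begin{lem}\label{zero}
Let $\sigma$ be a shift bound for $A$, and let $L\subset A$ be a
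finite-dimensional $L(0)$-stable subspace. Then one constant $C$ in the
definition serves for all $a\in L$. Moreover, there is a constant $C$ such
that for all $a\in L$ and all $D$,
\[
\ord_0\bigl(\Y(a,z)e_1\wedge\dots\wedge\Y(a,z)e_D\bigr)\ge\sigma_D-CD.
\]
\end{lem}

\begin{proof}
For each positive integer $C$, the elements of $L$ for which $C$ serves
form a Zariski-closed set. These countably many sets cover $L$, so one of
them equals $L$. By (\ref{conj}) and the choice of the $e_j$, the exterior
product in the statement is
\[
z^{-h_N(D)}z^{L(0)}\Lambda_D(z^{-L(0)}a).
\]
Since $z^{-L(0)}a\in L$, only components of weight at least
$h_N(D)+\sigma_D-CD$ occur. They are polynomials of degree $D$ in the
coordinates of $z^{-L(0)}a$, and these coordinates have order at least
$-C$.
\end{proof}

Shift bounds add under the tensor product:

\begin{prop}\label{add}
If $\sigma$ and $\tau$ are shift bounds for $A$ and $B$, respectively,
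then $\sigma+\tau$ is a shift bound for $A\boxtimes B$.
\end{prop}

\begin{proof}
Let $u\in A\boxtimes B$, and put $W=(A\boxtimes B)\boxtimes N$. Suppose
that $\Lambda_D(u)$ has a nonzero component of weight $w$. We must show
that
\begin{equation}\label{goal}
w\ge h_N(D)+\sigma_D+\tau_D-CD,
\end{equation}
with $C$ independent of $D$ and $w$. Let $\F$ be as in Section 2, and let
$\Phi^0\in\F$ be the continuation of $\Y(\Y(a,z-1)b,1)e$.

We first produce a nonzero exterior product. Let $b_0$ generate $B$, and
let $u_h$ be the nonzero homogeneous components of $u$. By Proposition
\ref{single} there are $a_h\in A$ such that $a_h\boxtimes b_0-u_h$ has
components only in weights greater than $h$. Choose finite-dimensional
$L(0)$-stable subspaces $L_A\subset A$ containing the $a_h$ and
$L_B\subset B$ containing $b_0$; they do not depend on $D$. Put
\[
\zeta=z-1,\qquad a(\zeta)=\sum_h\zeta^{L(0)-h}a_h\in L_A,\qquad
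b(\zeta)=\zeta^{L(0)}b_0\in L_B.
\]
By (\ref{conj}),
\[
\Y(a(\zeta),\zeta)b(\zeta)=\sum_h\zeta^{L(0)-h}(a_h\boxtimes b_0).
\]
This series has no negative powers of $\zeta$, and its coefficient of
$\zeta^0(\log\zeta)^0$ is $u$. The corresponding coefficient of
$\bigwedge_{j\le D}\Phi^0(a(\zeta),b(\zeta),e_j;z)$ is therefore
$\Lambda_D(u)$. Consequently there are constant vectors $a\in L_A$ and
$b\in L_B$ for which the weight $w$ component of
$\bigwedge_{j\le D}\Phi^0(a,b,e_j;z)$ is not identically zero. These
vectors may depend on $D$ and $w$, but our estimates will be uniform on
$L_A\times L_B$.

Let $\Phi_1,\dots,\Phi_r$ be a basis of $\F$, and regard
$\vec\Phi=(\Phi_1,\dots,\Phi_r)$ as a function with values in
$\C^r\otimes\overline W$. Let $\Theta(z)$ be the weight $w$ component of
\[
\vec\Phi(a,b,e_1;z)\wedge\dots\wedge\vec\Phi(a,b,e_D;z).
\]
It takes values in a finite-dimensional space. It is nonzero, because
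$\Phi^0$ is a linear combination of the $\Phi_i$.

Next we estimate the orders of $\Theta$. By (\ref{ezero}), near $0$ it is
obtained from $\bigwedge_{j\le D}\Y(a,z)e_j$ by applying a map independent
of $z$. So Lemma \ref{zero} gives
\begin{equation}\label{o0}
\ord_0\Theta\ge\sigma_D-CD.
\end{equation}
By (\ref{eone}), every matrix coefficient of $\vec\Phi(a,b,e;z)$ has order
at least $-C$ at $1$, uniformly in $e$ and in the element of $W'$. Hence
\begin{equation}\label{o1}
\ord_1\Theta\ge-CD.
\end{equation}
By (\ref{einf}), near $\infty$ the function $\Theta$ is obtained from
$\Lambda_D(b)$ by applying the $D$-th exterior power of an intertwining
operator evaluated at $(a,z)$. The part of this exterior power that maps
weight $w'$ to weight $w$ involves only exponents of $z$ that are at most
$w-w'+CD$. Only weights $w'\ge h_N(D)+\tau_D-CD$ occur in $\Lambda_D(b)$.
Thus
\begin{equation}\label{oinf}
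\ord_\infty\Theta\ge h_N(D)+\tau_D-w-CD.
\end{equation}

Finally we remove the monodromy. An element of $\F$ is determined by its
values at one point $z_0$, since differentiation in $z$ amounts to
applying $L(-1)$ to the first argument. We can therefore choose $r$ scalar
matrix coefficients of $\vec\Phi$ forming the columns of an $r\times r$
matrix $G(z)$ with $G(z_0)$ invertible. The matrix $G$ is independent of
$D$.

Under monodromy, $G$ and $\vec\Phi$ are multiplied on the left by the same
constant matrix. So $\det G$ has multiplicative monodromy. In view of its
expansions at $0$, $1$ and $\infty$, it equals $z^\alpha(z-1)^\beta$ times
a nonzero rational function, with $\alpha$ and $\beta$ real. Hence there
is a finite set $\Sigma\supset\{0,1,\infty\}$ such that $G^{-1}$ is
holomorphic off $\Sigma$ and has order at least $-C$ on $\Sigma$. The
matrix coefficients of $(G^{-1}\otimes1)\vec\Phi$ are single-valued and
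have finite order at each point, so they are rational.

The operator $\bigwedge^D(G^{-1}\otimes1)$ preserves weights and is
invertible off $\Sigma$. Applying it to $\Theta$, we obtain a nonzero
vector of rational functions, regular off $\Sigma$, whose order at each
point of $\Sigma$ is at least that of $\Theta$ minus $CD$. The orders of a
nonzero rational function add up to zero. Together with
(\ref{o0})--(\ref{oinf}), this gives (\ref{goal}).
\end{proof}

In the opposite direction, we have:

\begin{prop}\label{upper}
If $\sigma$ is a shift bound for $V^{\oplus n}$, where $n\ge1$, then
\[
\sigma_D\le h_N(D)-\frac1n\,h_N(nD)+CD.
\]
\end{prop}

\begin{proof}
Choose linearly independent homogeneous vectors $v_1,\dots,v_n\in V$. The
vector $(v_1,\dots,v_n)$ generates $V^{\oplus n}$. By Proposition
\ref{single}, with $A=V$ and $m=0$, there are $u_1,\dots,u_n\in V$ such
that the weight zero component of $Y(u_\alpha,1)v_\beta$ is
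$\delta_{\alpha\beta}\one$. Let $L\subset V$ be a finite-dimensional
graded subspace containing the $u_\alpha$.

For $a=(a_1,\dots,a_n)\in L^{\oplus n}$, let $\Delta(z)$ be the
determinant of the $nD\times nD$ matrix whose entry in row $(\alpha,i)$
and column $(\beta,j)$ is the rational function
\[
\langle e_i',Y(a_\alpha,z)Y(v_\beta,1)e_j\rangle,
\qquad 1\le\alpha,\beta\le n,\quad 1\le i,j\le D.
\]
It is regular off $\{0,1,\infty\}$. If we substitute
$a_\alpha=\zeta^{L(0)}u_\alpha$ with $\zeta=z-1$, then by associativity
this entry becomes
\[
\zeta^{-\wt v_\beta}\bigl(\delta_{\alpha\beta}\delta_{ij}+O(\zeta)\bigr).
\]
So $\Delta\ne0$ for some constant $a\in L^{\oplus n}$, which we now fix.
Associativity also gives $\ord_1\Delta\ge-CD$.

For $|z|>1$ the entry is
\[
\sum_l\langle e_i',Y(a_\alpha,z)e_l\rangle
\langle e_l',Y(v_\beta,1)e_j\rangle,
\]
and its $l$-th term has degree at most $\wt e_i-\wt e_l+C$ in $z$. Each
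term in the Cauchy--Binet expansion of $\Delta$ involves $nD$ distinct
values of $l$. Hence
\[
\ord_\infty\Delta\ge h_N(nD)-nh_N(D)-CD.
\]

For $|z|<1$ the entry is $\langle e_i',Y(v_\beta,1)Y(a_\alpha,z)e_j\rangle$.
Now $V^{\oplus n}\boxtimes N=N^{\oplus n}$, with
$\Y(a,z)e=(Y(a_\alpha,z)e)_\alpha$. So for each $\beta$, the column
$(\beta,j)$ is the image of $\Y(a,z)e_j$ under a linear map independent of
$z$ and $j$. Therefore $\Delta$ is the value of a $z$-independent
multilinear form on $n$ copies of $\bigwedge_{j\le D}\Y(a,z)e_j$. By Lemma
\ref{zero},
\[
\ord_0\Delta\ge n\sigma_D-CD.
\]
The sum of the three orders is at most zero, and the assertion follows.
\end{proof}

\section{Quantum dimensions and Frobenius--Perron dimensions}

We pass from sums of weights to graded dimensions by means of the
following lemma, a form of the majorization inequality of Weyl and
Tomi\'c.

\begin{lem}\label{major}
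Let $p_1\le p_2\le\cdots$ be real numbers, and let $(a^{(i)}_j)_{j\ge1}$,
$1\le i\le m$, be real sequences such that
\[
\sum_{i=1}^m\sum_{j\le D}a^{(i)}_j\le m\sum_{j\le D}p_j+CD
\quad\text{for all }D.
\]
Then for $0<q<1$, and with the same constant $C$,
\[
\Bigl(\sum_jq^{p_j}\Bigr)^m\le q^{-C}\prod_{i=1}^m\sum_jq^{a^{(i)}_j}.
\]
\end{lem}

\begin{proof}
Put $s_j=(\sum_ia^{(i)}_j-C)/m$. By convexity,
\[
q^{s_j}-q^{p_j}\ge|\log q|\,q^{p_j}(p_j-s_j).
\]
The partial sums of $p_j-s_j$ are nonnegative and $q^{p_j}$ is
nonincreasing. Summation by parts gives
$\sum_{j\le D}q^{p_j}\le\sum_{j\le D}q^{s_j}$. Now apply H\"older's
inequality to the right-hand side and let $D\to\infty$.
\end{proof}

The next inequality does not require rigidity.

\begin{thm}\label{ineq}
For any modules $A_1,\dots,A_k$ and $N$, there is a constant $C$ such that
for $0<q<1$,
\[
\dim\Hom_V(A_1\boxtimes\dots\boxtimes A_k,V)\cdot\ch_N(q)^k
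\le q^{-C}\prod_{i=1}^k\ch_{A_i\boxtimes N}(q).
\]
\end{thm}

\begin{proof}
Let $n$ be the dimension on the left. We may assume that $n\ge1$ and
$N\ne0$. Since $V$ is irreducible, $V^{\oplus n}$ is a quotient of
$A_1\boxtimes\dots\boxtimes A_k$. The tensor product is right exact,
associative and commutative, so each $A_i\boxtimes N$ is nonzero. By
Remark \ref{easy} and Proposition \ref{add}, the sequence
$\sum_i(h_{A_i\boxtimes N}(D)-h_N(D))$ is a shift bound for
$V^{\oplus n}$. Proposition \ref{upper} then gives
\[
\sum_{i=1}^kh_{A_i\boxtimes N}(D)+\frac1n\,h_N(nD)\le(k+1)h_N(D)+CD.
\]

Let $p_j=\wt e_j$, and let $b_j$ be the average of
$p_{n(j-1)+1},\dots,p_{nj}$. Then $\sum_{j\le D}b_j=h_N(nD)/n$. By the
inequality of arithmetic and geometric means,
$\sum_jq^{b_j}\le\ch_N(q)/n$. We apply Lemma \ref{major} with $m=k+1$ to
the weights of the modules $A_i\boxtimes N$ and the sequence $(b_j)$. This
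yields
\[
\ch_N(q)^{k+1}\le q^{-C}\,\frac{\ch_N(q)}n\prod_{i=1}^k
\ch_{A_i\boxtimes N}(q),
\]
as required.
\end{proof}

Now suppose that the module category is rigid. It is then a finite tensor
category, and we recall the following from \cite{EGNO}. The tensor product
is exact, and duality preserves lengths. The Grothendieck ring is
transitive: given irreducible modules $M$ and $M_1$, there is an
irreducible $L$ such that $M_1$ is a composition factor of
$L\boxtimes M$. The function $\FP$ is the unique character of this ring
that is positive on the irreducible modules.

\begin{thm}\label{main}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra of CFT type
whose module category is rigid. Then for every module $W$ the limit
$\qdim W$ exists, and
\[
\qdim W=\FP W.
\]
In particular, $\qdim(A\boxtimes B)=\qdim A\cdot\qdim B$ for all modules
$A$ and $B$.
\end{thm}

\begin{proof}
The case $V=\C\one$ is trivial. Let $M^0=V,M^1,\dots,M^s$ be the
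irreducible modules, and put $d_j=\FP M^j$. Let $P$ be the direct sum of
their projective covers, and put $\lambda=\FP P$. For any module $W$, the
dimension of $\Hom_V(P,W)$ is the length of $W$. So by rigidity,
\[
\dim\Hom_V(P^{\boxtimes(k+1)},V)=\operatorname{length}(P^{\boxtimes k})
\ge\frac{\lambda^k}{\max_jd_j}.
\]
We apply Theorem \ref{ineq} to $k+1$ copies of $P$, take $(k+1)$-th roots,
and let first $q\to1$ and then $k\to\infty$. The result is
\begin{equation}\label{liminf}
\liminf_{q\to1^-}\frac{\ch_{P\boxtimes M^j}(q)}{\ch_{M^j}(q)}\ge\lambda
\quad\text{for all }j.
\end{equation}

Let $T_{ij}$ be the multiplicity of $M^i$ as a composition factor of
$P\boxtimes M^j$. By transitivity, all $T_{ij}$ are positive. The row
vector $d=(d_j)$ satisfies $dT=\lambda d$, so $\lambda$ is the Perron
eigenvalue of $T$. Let $\rho$ be a positive column vector with
$T\rho=\lambda\rho$.

Let $\delta=(\delta_j)$ be any limit point, as $q\to1^-$, of the
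probability vectors with coordinates $\ch_{M^j}(q)/\sum_i\ch_{M^i}(q)$. By
(\ref{liminf}), the coordinates of $\delta T-\lambda\delta$ are
nonnegative. But $(\delta T-\lambda\delta)\rho=0$, so they all vanish. By
Perron's theorem, $\delta=d/\sum_id_i$. Thus there is only one limit
point, and since $d_0=1$ we get $\qdim M^j=d_j$. Both $\ch$ and $\FP$ are
additive on composition factors, so the theorem follows.
\end{proof}

\section{The module of minimal conformal weight}

In this section $V\ne\C\one$ is strongly rational, of central charge $c$.
Its module category is rigid by \cite{H3}, so Theorem \ref{main} applies.
Let $h_j$ be the conformal weight of $M^j$ and let $n_j$ be the dimension
of its lowest weight space. Set
\[
h_{\min}(V)=\min_jh_j,\qquad\tilde c=c-24h_{\min}(V).
\]

Let $S$ be the matrix by which $\tau\mapsto-1/\tau$ acts on the trace
functions of the $M^j$ \cite{Z}. By \cite{H2}, $S$ is symmetric, $S^2$ is
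the permutation matrix given by taking contragredients, all $S_{0i}$ are
nonzero, and the maps $M^j\mapsto S_{ji}/S_{0i}$ are exactly the
characters of the fusion ring. So there is a unique index $o$ with
\begin{equation}\label{o}
S_{jo}=d_jS_{0o}\quad\text{for all }j.
\end{equation}

\begin{thm}\label{unique}
The module $M^o$ is the only irreducible module of conformal weight
$h_{\min}(V)$. Moreover, $S_{0o}=(\sum_jd_j^2)^{-1/2}$, and as $t\to0^+$,
\begin{equation}\label{asymp}
\ch_{M^j}(e^{-2\pi t})\sim n_o\,d_j\,S_{0o}\,e^{\pi\tilde c/12t}.
\end{equation}
\end{thm}

\begin{proof}
Let $I=\{i\mid h_i=h_{\min}(V)\}$. The modular transformation law gives
\[
\lim_{t\to0^+}e^{-\pi\tilde c/12t}\ch_{M^j}(e^{-2\pi t})
=\sum_{i\in I}n_iS_{ji}.
\]
Call this limit $\delta_j$. By Theorem \ref{main}, $\delta_j=d_j\delta_0$.
So by (\ref{o}), the vector $(\delta_j)$ is a multiple of the $o$-th
column of $S$. The columns of $S$ are linearly independent and the $n_i$
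are nonzero, so $I=\{o\}$. This proves the first assertion and
(\ref{asymp}).

Since $\delta_0=n_oS_{0o}$ is a nonzero limit of positive numbers,
$S_{0o}>0$. The contragredient of $M^o$ also has weight $h_{\min}(V)$, and
so it is isomorphic to $M^o$. Therefore
$1=(S^2)_{oo}=S_{0o}^2\sum_jd_j^2$.
\end{proof}

\begin{coro}\label{sub}
If $U\subset V$ is a strongly rational subalgebra with the same conformal
vector, then $h_{\min}(U)=h_{\min}(V)$.
\end{coro}

\begin{proof}
By Theorem \ref{main} for $U$, the quotient $\ch_V/\ch_U$ has a finite
positive limit. So the exponents in (\ref{asymp}) for $U$ and for $V$ are
equal.
\end{proof}

We shall need two facts about orbifolds by a finite group $G$ of
automorphisms of $V$. The first is that $V^G$ is strongly rational. This
is due to Carnahan and Miyamoto \cite{CM} for solvable $G$, and to Riesen
\cite{R}, using \cite{Mc1}, in general. We need the general case only for
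the first assertion of Corollary \ref{moller}.

The second fact comes from \cite{DM} and \cite{MT}. Let $g\ne1$ generate
$G$. If $g$ acts compatibly on an irreducible $V$-module, then its
eigenspaces are pairwise inequivalent irreducible $V^G$-modules. Also, an
irreducible $g$-twisted module and an irreducible untwisted module have no
irreducible $V^G$-submodule in common.

\begin{thm}\label{onedim}
The lowest weight space of $M^o$ is one-dimensional. Consequently, as
$t\to0^+$,
\[
\ch_{M^j}(e^{-2\pi t})\sim
\frac{d_j}{\sqrt{\sum_id_i^2}}\;e^{\pi\tilde c/12t}.
\]
\end{thm}

\begin{proof}
Let $U\subset V\otimes V$ be the fixed-point subalgebra of the
transposition. It is strongly rational, and by Corollary \ref{sub},
$h_{\min}(U)=h_{\min}(V\otimes V)=2h_o$. The symmetric and antisymmetric
parts of $M^o\otimes M^o$ are inequivalent irreducible $U$-modules. If
$n_o\ge2$, both have conformal weight $2h_o$. This contradicts Theorem
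\ref{unique} for $U$.
\end{proof}

\begin{exam}
For the Virasoro minimal model with $c=-22/5$, the module $M^o$ is
$L(-22/5,-1/5)$. The fusion rule $M^o\boxtimes M^o=V\oplus M^o$ gives
$d_o=(1+\sqrt5)/2$, and Theorem \ref{main} recovers the classical value of
the Rogers--Ramanujan quotient at $q=1$. The categorical dimension of
$M^o$, by contrast, is $(1-\sqrt5)/2$.
\end{exam}

The positivity condition can now be read off from the growth of $V$ alone,
or from the $S$-matrix alone:

\begin{coro}\label{positive}
The following statements are equivalent:
\begin{enumerate}
\item $h_j>0$ for all $j\ne0$.
\item $\tilde c=c$.
\item $S_{j0}/S_{00}>0$ for all $j$.
\end{enumerate}
\end{coro}

\begin{proof}
By Theorem \ref{unique}, each of the first two statements says that $o=0$.
So does the third, since $\FP$ is the only positive character of the
fusion ring.
\end{proof}

Finally, we obtain the conjecture of \cite{Mo}, together with a form of it
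that assumes no positivity.

\begin{coro}\label{moller}
If $V$ satisfies the positivity condition, then so does $V^G$ for every
finite group $G$ of automorphisms. For any strongly rational $V$ and any
automorphism $g\ne1$ of finite order, every irreducible $g$-twisted module
has conformal weight strictly greater than $h_{\min}(V)$.
\end{coro}

\begin{proof}
The first assertion follows from Corollaries \ref{sub} and \ref{positive}.
For the second, let $U=V^{\langle g\rangle}$. By Corollary \ref{sub} and
Theorem \ref{unique}, $U$ has exactly one irreducible module of weight at
most $h_{\min}(V)$, and this module occurs in $M^o$. It therefore does not
occur in any irreducible $g$-twisted module.
\end{proof}

\section*{Appendix: Finite orbifolds without $C_2$-cofiniteness}
\setcounter{thm}{0}
\renewcommand{\thethm}{A.\arabic{thm}}

In \cite{DJX}, the quantum dimensions of the $V^G$-modules occurring in
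$V$ were computed under rationality and positivity hypotheses. For these
modules only rational four-point functions are involved, and our argument
works for any simple vertex operator algebra whose graded dimension
converges.

\begin{prop}
Let $V$ be a simple vertex operator algebra of CFT type such that
$\ch_V(q)<\infty$ for $0<q<1$, and let $G$ be a finite group of
automorphisms of $V$. For an irreducible character $\chi$ of $G$, let
$V_\chi$ be its multiplicity space in $V$. Then
\[
\lim_{q\to1^-}\frac{\ch_{V_\chi}(q)}{\ch_{V^G}(q)}=\chi(1),\qquad
\lim_{q\to1^-}\frac{\ch_V(q)}{\ch_{V^G}(q)}=|G|.
\]
\end{prop}

\begin{proof}
By the orthogonality of characters, it suffices to show that
$\tr_Vgq^{L(0)}/\ch_V(q)\to0$ for each $g\ne1$. Let $T$ be the order of
$g$, and let $V^j$, $j\in\mathbb Z/T\mathbb Z$, be its eigenspace with
eigenvalue $e^{2\pi ij/T}$. Each $V^j$ is nonzero \cite{DM} and contains a
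vector of positive weight. Since $L(-1)$ is injective in positive weights,
each $V^j$ is infinite-dimensional.

Take a nonzero homogeneous $v\in V^1$. By simplicity and Proposition 3.4
of \cite{HLLZ}, $\one$ is a linear combination of vectors $u_mv$. Taking
components, we find a homogeneous $u\in V^{-1}$ such that $u_mv=\one$,
where $m=\wt u+\wt v-1$. As there are no negative weights,
\[
Y(u,\zeta)v=\zeta^{-m-1}(\one+O(\zeta)).
\]

Fix $j$. Let $e_1,e_2,\dots$ be a homogeneous basis of $V^j$ in order of
increasing weight, and set
\[
\Delta(z)=\det\bigl(\langle e_k',Y(u,z)Y(v,1)e_l\rangle\bigr)_{k,l\le D}.
\]
This rational function is regular off $\{0,1,\infty\}$. By associativity
it is nonzero, of order $-(m+1)D$ at $1$. Its expansions at $\infty$ and
at $0$ pass through $V^{j+1}$ and $V^{j-1}$, respectively. The
Cauchy--Binet formula gives
\begin{align*}
\ord_\infty\Delta&\ge h_{V^{j+1}}(D)-h_{V^j}(D)-CD,\\
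\ord_0\Delta&\ge h_{V^{j-1}}(D)-h_{V^j}(D)-CD.
\end{align*}
Hence $h_{V^{j+1}}(D)+h_{V^{j-1}}(D)\le2h_{V^j}(D)+CD$. By Lemma
\ref{major},
\[
\ch_{V^j}(q)^2\le q^{-C}\ch_{V^{j+1}}(q)\ch_{V^{j-1}}(q).
\]
So the ratios $r_j=\ch_{V^{j+1}}/\ch_{V^j}$ satisfy $r_{j-1}\le q^{-C}r_j$
for all $j$ modulo $T$. Their product is $1$, so each of them tends to $1$
as $q\to1^-$. Since the $T$-th roots of unity add up to zero, the
assertion follows.
\end{proof}

\begin{thebibliography}{EGNO}

\bibitem[CM]{CM} S. Carnahan and M. Miyamoto, Regularity of fixed-point
vertex operator subalgebras, arXiv:1603.05645.

\bibitem[CG]{CG} T. Creutzig and T. Gannon, Logarithmic conformal field
theory, log-modular tensor categories and modular forms, \emph{J. Phys. A}
{\bf 50} (2017), 404004.

\bibitem[DJX]{DJX} C. Dong, X. Jiao and F. Xu, Quantum dimensions and
quantum Galois theory, \emph{Trans. Amer. Math. Soc.} {\bf 365} (2013),
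6441--6469.

\bibitem[DM]{DM} C. Dong and G. Mason, On quantum Galois theory,
\emph{Duke Math. J.} {\bf 86} (1997), 305--321.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik,
\emph{Tensor Categories}, Amer. Math. Soc., Providence, 2015.

\bibitem[G]{G} T. Gannon, Comments on nonunitary conformal field theory,
\emph{Nucl. Phys. B} {\bf 670} (2003), 335--358.

\bibitem[H1]{H1} Y.-Z. Huang, Differential equations and intertwining
operators, \emph{Commun. Contemp. Math.} {\bf 7} (2005), 375--400.

\bibitem[H2]{H2} Y.-Z. Huang, Vertex operator algebras and the Verlinde
conjecture, \emph{Commun. Contemp. Math.} {\bf 10} (2008), 103--154.

\bibitem[H3]{H3} Y.-Z. Huang, Rigidity and modularity of vertex tensor
categories, \emph{Commun. Contemp. Math.} {\bf 10} (2008), 871--911.

\bibitem[H4]{H4} Y.-Z. Huang, Cofiniteness conditions, projective covers
and the logarithmic tensor product theory, \emph{J. Pure Appl. Algebra}
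{\bf 213} (2009), 458--475.

\bibitem[HLLZ]{HLLZ} Y.-Z. Huang, J. Lepowsky, H. Li and L. Zhang, On the
concepts of intertwining operator and tensor product module in vertex
operator algebra theory, \emph{J. Pure Appl. Algebra} {\bf 204} (2006),
507--535.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic
tensor category theory for generalized modules for a conformal vertex
algebra, I--VIII, arXiv:1012.4193 and its sequels.

\bibitem[KW]{KW} V. Kac and M. Wakimoto, Modular and conformal invariance
constraints in representation theory of affine algebras, \emph{Adv. Math.}
{\bf 70} (1988), 156--236.

\bibitem[LL]{LL} J. Lepowsky and H. Li, \emph{Introduction to Vertex
Operator Algebras and Their Representations}, Birkh\"auser, Boston, 2004.

\bibitem[Li]{Li} H. Li, Representation theory and tensor product theory
for vertex operator algebras, Ph.D. thesis, Rutgers University, 1994.

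\bibitem[Lo]{Lo} R. Longo, An analogue of the Kac--Wakimoto formula and
black hole conditional entropy, \emph{Comm. Math. Phys.} {\bf 186} (1997),
451--479.

\bibitem[MMS]{MMS} S. Mathur, S. Mukhi and A. Sen, Differential equations
for correlators and characters in arbitrary rational conformal field
theories, \emph{Nucl. Phys. B} {\bf 312} (1989), 15--57.

\bibitem[Mc1]{Mc1} R. McRae, On rationality for $C_2$-cofinite vertex
operator algebras, arXiv:2108.01898.

\bibitem[Mc2]{Mc2} R. McRae, Rigidity for pivotal braided r-categories of
moderate growth and applications to vertex operator algebras,
arXiv:2611.17732.

\bibitem[Mi]{Mi} M. Miyamoto, Modular invariance of vertex operator
algebras satisfying $C_2$-cofiniteness, \emph{Duke Math. J.} {\bf 122}
(2004), 51--91.

\bibitem[MT]{MT} M. Miyamoto and K. Tanabe, Uniform product of
$A_{g,n}(V)$ for an orbifold model $V$ and $G$-twisted Zhu algebra,
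\emph{J. Algebra} {\bf 274} (2004), 80--96.

\bibitem[Mo]{Mo} S. M\"oller, Orbifold vertex operator algebras and the
positivity condition, arXiv:1803.03702.

\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds,
arXiv:2611.03611.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator
algebras, \emph{J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}
\end{document}
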